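\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,stmaryrd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Ff}{\mathfrak F}
\newcommand{\Zf}{\mathfrak Z}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Bb}{\mathbf B}
\newcommand{\Cb}{\mathbf C}
\newcommand{\Ib}{\mathbf I}
\newcommand{\sd}{\mathsf d}
\newcommand{\st}{\mathsf t}
\newcommand{\sS}{\mathsf S}
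\newcommand{\sm}{\mathsf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}{\boldsymbol\eta\circ}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\dv}{div}

\title[Higher order rectifiability of flat singular points]{Higher order rectifiability of the flat singular points of area-minimizing integral currents with singularity degree larger than $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Lellis and Skorobogatova proved that, for an $m$-dimensional area-minimizing integral current, the flat singular points with singularity degree larger than $1$ form an $(m-2)$-rectifiable set. We strengthen this in two ways. For every density, we cover these points by countably many $(m-2)$-dimensional submanifolds with H\"older continuous tangent planes, leaving out only a set of dimension at most $m-3$. For density $2$, in a smooth ambient manifold, we show that they are rectifiable of class $C^\infty$. At almost every such point the current has, in suitable smooth coordinates, contact of infinite order with the product of $\R^{m-2}$ and a complex curve $u^2=w^\ell$.
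\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $T$ be an $m$-dimensional area-minimizing integral current in a Riemannian manifold $\Sigma$ of dimension $m+n$, $n\ge2$, which we regard as embedded in a Euclidean space. All our statements concern points away from $\spt(\partial T)$. By Almgren's theorem \cite{Alm,DS2,DS3,DS4}, the singular set of $T$ has dimension at most $m-2$. A singular point is \emph{flat} if one of its tangent cones is a plane, necessarily with an integer multiplicity $Q\geq 2$. De Lellis and Skorobogatova \cite{DSk1} attached to such a point $p$ its \emph{singularity degree} $\mathrm I(T,p)\in[1,\infty[$, which measures the order of contact between the sheets of $T$. Following them, we write $\Ff_{Q,>1}(T)$ for the set of flat singular points with density $Q$ and $\mathrm I(T,p)>1$.

The main theorem of \cite{DSk2} states that $\Ff_{Q,>1}(T)$ is $(m-2)$-rectifiable when $\Sigma$ is of class $C^{3,\kappa_0}$. That is, countably many $C^1$ submanifolds of dimension $m-2$ cover it up to an $\Hc^{m-2}$-null set. We improve both the size of the exceptional set and the regularity of the submanifolds. The singular set is discrete when $m=2$, so we assume throughout that $m\ge3$.

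\begin{theorem}\label{t:all}
Let $\Sigma$ be of class $C^{3,\kappa_0}$, $\kappa_0>0$, and let $Q\ge2$. There is a set $\Zf$ of Hausdorff dimension at most $m-3$ with the following properties.
\begin{itemize}
\item[(i)] $\Ff_{Q,>1}(T)\setminus\Zf$ is contained in a countable union of $(m-2)$-dimensional submanifolds, each of class $C^{1,\gamma}$ for some $\gamma>0$.
\item[(ii)] At every $p\in\Ff_{Q,>1}(T)\setminus\Zf$ the degree $\mathrm I(T,p)$ is rational with denominator at most $Q$. The rescaled normal approximations of $T$ at $p$ converge at a power rate to a unique limit, which is a function of two variables.
\end{itemize}
\end{theorem}

The precise form of (ii) is Proposition \ref{p:unique}. For density $2$ we obtain rectifiability of every order, together with a normal form.

\begin{theorem}\label{t:smooth}
Let $\Sigma$ be of class $C^\infty$.
\begin{itemize}
\item[(i)] Countably many $(m-2)$-dimensional submanifolds of class $C^\infty$ cover $\Ff_{2,>1}(T)$ up to an $\Hc^{m-2}$-null set.
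\item[(ii)] For $\Hc^{m-2}$-a.e.\ $p\in\Ff_{2,>1}(T)$ there are smooth coordinates $(w,u_1,y,u')\in\C\times\C\times\R^{m-2}\times\R^{n-2}$ on $\Sigma$, centered at $p$, such that, with $\ell=2\,\mathrm I(T,p)\in\N$,
\[
\sup_{q\in\spt(T)\cap\Bb_r(p)}\dist\big(q,\{u_1^2=w^\ell,\ u'=0\}\big)=O(r^j)\qquad\text{for every }j\in\N.
\]
\end{itemize}
\end{theorem}

One would like to have Theorem \ref{t:smooth}(i) for every $Q$. We do not prove this: for $Q\ge3$ our result is Theorem \ref{t:all}. The proof of Theorem \ref{t:smooth} uses that the blow-ups have multiplicity one and that a double point of a complex curve is quasi-homogeneous. Both facts fail in higher density.

\subsection{Comparison with earlier works}
The rectifiability of the whole singular set was proved by De Lellis, Minter and Skorobogatova \cite{DSk1,DSk2,DMS}, using the techniques of Naber and Valtorta \cite{NV,DMSV}. It was proved independently in the program of Krummel and Wickramasekera. Caldini and Skorobogatova \cite{CS} later obtained measure and Minkowski content bounds for flat singular points of locally highest density.

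The results closest to ours are those of Krummel and Wickramasekera \cite{KW3,KW4}, which extend to currents their work \cite{KW0} on Dir-minimizing functions. Among other things, they prove uniqueness of the blow-up, with a power rate, at $\Hc^{m-2}$-a.e.\ branch point. The new point in Theorem \ref{t:all} is thus the dimension of the exceptional set. A power rate gives a H\"older exponent for the tangent planes of the singular set, but no second derivatives. To our knowledge, not even $C^2$-rectifiability was known in the setting of Theorem \ref{t:smooth}.

Higher regularity of a singular set has been obtained when the set has no holes, see \cite{Kr,HR}. Holes cannot be ruled out in a smooth metric, where Liu \cite{Liu} has constructed minimizers with fractal singular sets, and they are the main difficulty here. Theorem \ref{t:smooth} is the analogue, for the singular set, of the higher order rectifiability of varifolds due to Menne \cite{Men} and to Brena, De Lellis and Franceschini \cite{BDF}.

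\subsection{Outline of the proofs}
In Part \ref{part:all} we bound the distance of the frequency from a discrete set \emph{linearly} by its pinching at $m-1$ independent points. This rests on an identity which goes back to Simon \cite{Sim93} and was adapted to multi-valued functions in \cite{KW0}. Consequently, the points where the frequency converges slowly lie, at most scales, near an $(m-3)$-plane. A counting argument in the style of Cheeger and Naber \cite{CN} then bounds their dimension.

In Part \ref{part:two} we construct coordinates in which all the varieties $\{u=c\,w^\alpha\}$ are minimal to infinite order. Testing the first variation with the weighted Euler field of this foliation gives a Caccioppoli inequality which remains valid across the holes. At a density point of the singular set, it shows that the holes carry a negligible part of the distance between $T$ and the model. The order of contact can then be improved indefinitely.

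\section{Preliminaries}\label{s:prelim}

We use the notation of \cite{DS0,DS1} for $Q$-valued maps. In particular $\Gc$ is the metric of $\mathcal A_Q$, $\av f$ is the average of $f$, and $\mathbf T_F$ is the current parametrized by $F$. We set $d:=m-2$, and $T_{p,r}$, $\Sigma_{p,r}$ are the images of $T$, $\Sigma$ under $q\mapsto(q-p)/r$. The constants $C$ may increase, and the positive constants $c$ and $\gamma$ may decrease, from one line to the next.

\subsection{Center manifolds}
We need the following summary of known results.

\begin{proposition}\label{p:known}
$\Ff_{Q,>1}(T)$ is a countable union of bounded sets $S$, each with constants $C,\gamma,r_0>0$ for which the following holds. At $p\in S$ the current has a unique tangent plane $\pi_p$. For $r\le r_0$ there are a center manifold $\Mc\subset\Sigma_{p,r}$, which is the graph of a map $\boldsymbol\varphi$ over $B_{200}\subset\pi_p$, and a Lipschitz $Q$-valued normal field $N=N_{p,r}$ on $\Mc$, such that $F(x)=\sum_i\llbracket x+N_i(x)\rrbracket$ takes values in $\Sigma_{p,r}$. Regard $N$ as a map on $B_{200}$ and set $h=h_{p,r}:=\|N\|_{L^2(B_1)}$. Then $h>0$ and
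\begin{gather}
\|\boldsymbol\varphi\|_{C^3}+\|N\|_{C^0}+\Lip(N)\le Cr^\gamma,\label{e:cm1}\\
\int(|N|^2+|DN|^2)\le Ch^2,\qquad\int|\av N|\le Ch^2,\label{e:cm2}\\
\mathbf M(T_{p,r}-\mathbf T_F)\le Cr^\gamma h^2\quad\text{in the unit normal tube of }\Mc.\label{e:cm3}
\end{gather}
As $r\downarrow0$, every $L^2$ limit of $N/h$ is homogeneous of degree $\mathrm I(T,p)$.
\end{proposition}

The sets $S$ come from the subdivisions in \cite[Sections 3 and 9]{DSk2}, and $\Mc$, $N$ are rescalings of the objects constructed in \cite[Sections 3 and 10]{DSk2}. Estimate \eqref{e:cm1} follows from \cite[Theorems 1.17 and 2.4]{DS3} and the decay of the excess. The first estimate in \eqref{e:cm2} and the last assertion follow from the bounds on the frequency, and from its convergence, in \cite[Sections 3.3, 4 and 10.4]{DSk2}. The two remaining estimates are the sums over Whitney regions computed in \cite[Sections 4 and 7]{DS4}.

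\begin{lemma}\label{l:slice}
Let $\Pi$ be a $C^1$ graph over $\pi_p^\perp$, with Lipschitz constant at most $Cr^\gamma$, which meets $\Mc$ at a point $x$ over $B_{150}$. If the slice of $\mathbf T_F$ by $\Pi$ is $\sum_{i=1}^Q\llbracket q_i\rrbracket$, then $\Gc(\sum_i\llbracket q_i\rrbracket,F(x))\le Cr^\gamma|N(x)|$.
\end{lemma}

\begin{proof}
In normal coordinates around $\Mc$ we have $\Pi=\{(\xi(v),v)\}$, with $\xi(0)=x$ and $\Lip(\xi)\le Cr^\gamma$. At an intersection point, $v$ is a value of $N(\xi(v))$. Hence $|v|\le2|N(x)|$, and $v$ is within $Cr^\gamma|N(x)|$ of a value of $N(x)$. The same holds along the linear homotopy from $\xi$ to the constant $x$. By homotopy invariance, each component of this neighborhood of the values of $N(x)$ carries the same multiplicity in the two slices.
\end{proof}

\subsection{Two estimates in flat cylinders}
Part (a) below is an immediate consequence of Almgren's strong approximation \cite[Theorem 2.4]{DS2}. Part (b) is \cite[Theorem 3.2]{DMS}.

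\begin{theorem}\label{t:flat}
Let $T$ be area-minimizing and without boundary in the cylinder $\Cb_4$ over a plane $\pi$, with projection $Q\llbracket B_4\rrbracket$. Let $E$ be its cylindrical excess and let $\mathbf A$ bound the second fundamental form of $\Sigma$. If $E+\mathbf A^2$ is small enough, then:
\begin{itemize}
\item[(a)] $\int_{\Cb_1}|\vec T-\vec\pi|^4\,d\|T\|\le C(E+\mathbf A^2)^{1+\gamma_1}$ for a dimensional $\gamma_1>0$;
\item[(b)] if $\Pi$ is a union of at most $Q$ planes parallel to $\pi$ and $E':=\int_{\Cb_2}\dist^2(\cdot,\Pi)\,d\|T\|\le1$, then $\dist^2(\cdot,\Pi)\le C(E'+\mathbf A^2)$ on $\spt(T)\cap\Cb_1$.
\end{itemize}
\end{theorem}

\part{Points of arbitrary density}\label{part:all}

\section{Approximation by almost minimizers}

\begin{definition}
A map $f\in W^{1,2}(U,\mathcal A_Q(\R^n))$ is a \emph{$\Lambda$-minimizer} if $\Dir(f)\le\Dir(g)+\Lambda\int\Gc(f,g)$ whenever $\{f\ne g\}\Subset U$.
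\end{definition}

\begin{lemma}\label{l:basic}
Let $f$ be a $\Lambda$-minimizer.
\begin{itemize}
\item[(i)] For every vector field $X$ and every function $\zeta$, smooth and compactly supported,
\begin{align}
\Big|\int|Df|^2\dv X-2\sum_i\langle Df_i,Df_i\,DX\rangle\Big|&\le\Lambda\int|X||Df|,\label{e:inner}\\
\Big|\int\zeta|Df|^2-\tfrac12|f|^2\Delta\zeta\Big|&\le\Lambda\int|\zeta||f|.\label{e:outer}
\end{align}
\item[(ii)] $|\Delta(\av f)|\le\Lambda$. The average and the average-free part of $f$ are $\Lambda$-minimizers. If $f$ splits into separated groups of sheets, each group is a $\Lambda$-minimizer on the covering space where it is defined.
\item[(iii)] For $U'\Subset U$ we have $\|f\|_{C^{0,c}(U')}+\|Df\|_{L^2(U')}\le C(\|f\|_{L^2(U)}+\Lambda)$. A sequence of $\Lambda_j$-minimizers which is bounded in $L^2$, with $\Lambda_j\to0$, subconverges locally uniformly and in energy to a Dir-minimizer.
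\end{itemize}
\end{lemma}

\begin{proof}
Inner and outer variations give (i), the bound on $\Delta(\av f)$, and the energy bound in (iii). The rest of (ii) holds because a competitor for one piece yields a competitor for $f$, and $\Dir$ splits. Next, compare $f$ with the Dir-minimizer having the same trace on $\partial B_\rho$. By \cite[Proposition 3.10]{DS0} and the Poincar\'e inequality, $D(\rho)=\Dir(f,B_\rho)$ satisfies
\[
D\le\frac{\rho D'}{m-2+c}+C\Lambda\rho^{1+m/2}D^{1/2}.
\]
This gives Morrey decay, hence the H\"older bound. The proof of \cite[Proposition 3.20]{DS0}, which tolerates errors tending to zero, gives the last assertion.
\end{proof}

Fix a smooth $\phi$ which equals $1$ on $[0,\frac12]$, vanishes on $[1,\infty[$, and has $\phi'<0$ in between. With $\phi$ and $\phi'$ evaluated at $|x-x_0|/\rho$, set
\[
H_f(x_0,\rho):=-\int\phi'\frac{|f|^2}{|x-x_0|},\qquad I_f(x_0,\rho):=\frac{\rho}{H_f(x_0,\rho)}\int\phi|Df|^2.
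\]
We call a $\Lambda$-minimizer on $B_{100}$ \emph{normalized} if it is average-free, $\|f\|_{W^{1,2}}\le C$, $\|f\|_{L^2(B_1)}\ge C^{-1}$, and $\Lambda$ is small in terms of $C$. A nontrivial Dir-minimizer cannot vanish on an open set. So, by compactness, a normalized $f$ has $H_f(x_0,\rho)\ge c$ for $|x_0|\le2$ and $\frac14\le\rho\le32$. In this range, the usual computation with \eqref{e:inner} and \eqref{e:outer} gives
\begin{equation}\label{e:mono}
\partial_\rho I_f=-\frac2{\rho H_f}\int\phi'\,\frac{|\partial_{x-x_0}f-I_f\,f|^2}{|x-x_0|}+O(\Lambda),
\end{equation}
where sums over the sheets are implicit. By \eqref{e:outer}, the frequencies of two normalized maps $f,f'$ differ by at most $C(\Lambda+\Lambda'+\|\Gc(f,f')\|_{L^2(B_\rho(x_0))})$.

\begin{proposition}\label{p:approx}
Let $S$ be as in Proposition \ref{p:known}. After decreasing $\gamma$ and $r_0$, for $p\in S$ and $r\le r_0$ there is a normalized $r^\gamma$-minimizer $f_{p,r}$ with
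\begin{equation}\label{e:close}
\|\Gc(f_{p,r},N_{p,r}/h_{p,r})\|_{L^2(B_{100})}\le Cr^\gamma.
\end{equation}
Suppose moreover that $p'\in S$, $|p-p'|\le2r$ and $\frac r2\le r'\le r$, and let $x'$ be the projection of $(p'-p)/r$ on $\pi_p$. Then $|\pi_p-\pi_{p'}|+|x'-(p'-p)/r|\le Cr^\gamma$, and the ratio $a:=rh_{p,r}/(r'h_{p',r'})$ lies in $[C^{-1},C]$. Identifying the two planes by a rotation within $Cr^\gamma$ of the identity,
\begin{equation}\label{e:compat}
\big\|\Gc\big(f_{p',r'},\,a\,f_{p,r}(x'+\tfrac{r'}r\,\cdot)\big)\big\|_{L^2(B_{40})}\le Cr^\gamma.
\end{equation}
\end{proposition}

We define $\Ib(p,r):=I_{f_{p,r}}(0,1)$. By Proposition \ref{p:known}, $\Ib(p,r)\to\mathrm I(T,p)$. From \eqref{e:compat} and \eqref{e:mono}, summing over dyadic scales for the second estimate, we get
\begin{gather}
|I_{f_{p,r}}(x',\rho)-\Ib(p',\rho r)|\le Cr^\gamma\qquad\text{for }\tfrac14\le\rho\le32,\label{e:freqcomp}\\
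\Ib(p,s)\le\Ib(p,r)+Cr^\gamma\qquad\text{for }s\le r.\label{e:almost}
\end{gather}

\subsection{Proof of Proposition \ref{p:approx}}
In this proof $\gamma$ is the exponent of Proposition \ref{p:known}.

\step{Step 1: Lipschitz competitors.} Let $\bar N$ be the component of $N$ tangent to $\Sigma_{p,r}$, written in an orthonormal frame which is $Cr^\gamma$-close to a constant one in $C^2$. The remaining component of $N$ is a function of $\bar N$ and is quadratically small. Conversely, every small Lipschitz map $\bar G$ into $\mathcal A_Q(\R^n)$ defines in this way a current $\mathbf T_G$ in $\Sigma_{p,r}$. If $\bar G=\bar N$ outside $B_{150}$, then $T_{p,r}+\mathbf T_G-\mathbf T_F$ is a competitor. Hence \eqref{e:cm3} gives $\mathbf M(\mathbf T_F)\le\mathbf M(\mathbf T_G)+Cr^\gamma h^2$.

Let $hf_0$ be the average-free part of $\bar N$, and take $\bar G=\av\bar N+hg$ with $g$ average-free. In the Taylor expansion of the mass \cite[Theorem 3.2]{DS1}, the linear terms of the two currents agree. Thus
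\begin{equation}\label{e:lipmin}
\Dir(f_0)\le\Dir(g)+Cr^c(1+\Dir(g))
\end{equation}
whenever $g$ is average-free, $g=f_0$ outside $B_{150}$, and $\Lip(g)\le CL$, where $L:=r^{\gamma/2}/h$. Note that $L\ge cr^{-\gamma/2}$ and $\Lip(f_0)\le Cr^{\gamma/2}L$.

\step{Step 2: Penalization.} Choose $R\in[100,101]$ with $\int_{\partial B_R}(|f_0|^2+|Df_0|^2)\le C$. For $\Lambda\le1$, let $f$ minimize $\Dir(g,B_R)+\Lambda\int_{B_R}\Gc(g,f_0)$ among the maps with the trace of $f_0$. It is average-free, and it is a $\Lambda$-minimizer by the triangle inequality.

Let $\boldsymbol\xi$ be Almgren's embedding of $\mathcal A_Q$, whose image is a Lipschitz retract of a Euclidean space \cite[Theorem 2.1]{DS0}. Composing competitors with the retraction, we see that $\boldsymbol\xi\circ f$ is a quasi-minimum of $\int(1+|D\cdot|^2)$. Its trace has an extension bounded in $W^{1,2m/(m-1)}$. By global higher integrability \cite[Chapter 6]{Giu}, $\|Df\|_{L^s(B_R)}\le C$ for some $s>2$.

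Extend $f$ by $f_0$ outside $B_R$. The set where the maximal function of $|Df|$ exceeds $L$ lies in $B_{102}$ and has measure at most $CL^{-s}$. Redefine $f$ there by Lipschitz extension and subtract the average. The resulting map is admissible in \eqref{e:lipmin}, and its energy is at most $\Dir(f)+CL^{2-s}$. Therefore
\[
\Lambda\int\Gc(f,f_0)\le\Dir(f_0)-\Dir(f)\le Cr^c .
\]
Take $\Lambda=r^{c/2}$ and $f_{p,r}:=f$. Then \eqref{e:close} follows from \eqref{e:cm2}, interpolating between $L^1$ and $W^{1,2}$.

\step{Step 3: Change of center and scale.} By \eqref{e:cm1}, \eqref{e:cm3} and the monotonicity formula, $\spt(T_{p,r})$ is $Cr^c$-close to both planes. This gives the first estimate. Let $\Mc',N',F',h'$ be the objects at $(p',r')$, written in the coordinates of $T_{p,r}$. The normal fiber of $\Mc'$ at $y$ meets $\Mc$ at a point $x(y)$, and $y\mapsto x(y)$ is $Cr^c$-close to the identity in $C^1$.

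By \eqref{e:cm3} and the slicing inequality, this fiber cuts $\mathbf T_F$ and $\mathbf T_{F'}$ in the same slice, except for a set of $y$ of measure at most $Cr^c$. For the other $y$, Lemma \ref{l:slice} shows that the average-free parts of $N'(y)$ and $N(x(y))$ are within $Cr^c|N(x(y))|$ of each other. The bounds \eqref{e:cm2} and the Sobolev inequality control the exceptional set, the averages, and the change of variables. We get $\|\Gc(N,N')\|_{L^2}\le Cr^c(h+h')$ on the ball in question. There the norms of $N$ and $N'$ are comparable to $h$ and $h'$. So $h$ and $h'$ are comparable, and \eqref{e:compat} follows from \eqref{e:close}.\qed

\section{A linear bound for the frequency}

Let $\mathcal L$ be the discrete set of positive rationals with denominator at most $Q$.

\begin{proposition}\label{p:gap}
Let $\alpha<\alpha^+$ be consecutive elements of $\mathcal L$ and let $\tau>0$. Let $f$ be a normalized $\Lambda$-minimizer with $I_f(0,16)\le\alpha^+-\tau$. Let $x_0=0$, and let $x_1,\dots,x_d\in\overline B_2$ satisfy $|x_1\wedge\dots\wedge x_d|\ge\tau$. Then, with a constant depending also on $\alpha$ and $\tau$,
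\[
I_f(0,16)-\alpha\le CW,\qquad W:=\Lambda+\max_j|I_f(x_j,32)-I_f(x_j,4)|.
\]
\end{proposition}

Write $x=(w,y)\in\R^2\times\R^d$, and let $\theta$ be the angle of $w$. In this section $\partial_w$ denotes the derivative along the vector $(w,0)$. A \emph{ring} is a set of points for which $(|w|,y)$ lies in a given open box $\Subset\,]0,\infty[\,\times\R^d$, or a connected finite cover of such a set.

\begin{lemma}\label{l:ring}
Let $U'\Subset U$ be rings and let $\alpha>0$. There is $C=C(U,U',\alpha,n,Q)$ such that, for every $\Lambda$-minimizer $f$ on $U$ and every function $\chi(|w|,y)$ with $|\chi|\le1$,
\[
\int_{U'}\chi\,(|\partial_\theta f|^2-\alpha^2|f|^2)\le C(X(f)+\Lambda^2),\qquad X(f):=\int_U|D_yf|^2+|\partial_wf-\alpha f|^2.
\]
\end{lemma}

\subsection{Proof of Lemma \ref{l:ring}}
Integrating along radial segments and segments in the $y$ directions, we obtain
\begin{equation}\label{e:spread}
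\int_U|f|^2\le C\int_{U'}|f|^2+CX(f).
\end{equation}
We argue by induction on $Q$. Let $Q=1$. Removing from $f$ its Fourier modes $e^{\pm i\alpha\theta}$, if the cover admits them, leaves the left hand side unchanged. It does not increase $X(f)$ or $\|\Delta f\|_{L^2}$. The resulting function satisfies $\|f\|_{L^2(U)}^2\le C(X(f)+\Lambda^2)$. Otherwise \eqref{e:spread} and compactness would give a nonzero harmonic function which is $\alpha$-homogeneous, independent of $y$, and lacks these modes. The Caccioppoli inequality concludes this case.

Let $Q>1$. Both $X$ and the left hand side split into contributions of the average and of the average-free part, so we may assume that $\av f=0$. If $X(f)+\Lambda^2\ge\eps\int_{U'}|f|^2$, the claim follows from \eqref{e:spread} and Lemma \ref{l:basic}(iii), with a constant depending on $\eps$.

Otherwise, fix a ring $U'\Subset U''\Subset U$. As $\eps\to0$, the maps $f/\|f\|_{L^2(U')}$ subconverge uniformly on $U''$ to a nontrivial average-free Dir-minimizer, $\alpha$-homogeneous and independent of $y$. If its singular set were nonempty, it would have dimension at least $m-1$, contradicting \cite[Theorem 0.11]{DS0}. So the limit consists locally of at least two disjoint harmonic sheets with constant multiplicities. Hence, for $\eps$ small enough, $f$ splits on $U''$ into maps with fewer than $Q$ values, defined on covers of $U''$ of degree at most $Q$. We apply the inductive assumption to each of them.\qed

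\subsection{Proof of Proposition \ref{p:gap}}
Let $a_j:=I_f(x_j,16)$ and $a:=a_0$. We may assume that $a\geq\alpha$ and that $W$ is small. Set $\mathcal S:=\{6<|x|<20\}$. Integrating \eqref{e:mono} over $[4,32]$ gives
\[
\int_{\mathcal S}|\partial_{x-x_j}f-a_jf|^2\le CW.
\]
Thus $F=|f|^2$ satisfies $\partial_xF=2aF$ and $\partial_{x_j}F=2(a-a_j)F$, up to errors $O(W^{1/2})$ in $L^1(\mathcal S)$. Since $[\partial_{x_j},\partial_x]=\partial_{x_j}$, we find that $\partial_{x_j}F=O(W^{1/2})$ as a distribution, and hence $|a-a_j|\le CW^{1/2}$. Choose coordinates in which the $x_j$ span $\{w=0\}$. Then
\begin{equation}\label{e:cyl}
\int_{\mathcal S}|D_yf|^2+|\partial_wf-af|^2\le CW.
\end{equation}
As seen in the previous proof, a homogeneous Dir-minimizer on a ring which is independent of $y$ consists of harmonic functions on covers of degree at most $Q$. Its degree therefore lies in $\mathcal L$. By compactness, $a-\alpha$ is as small as we wish when $W$ is small.

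Now test \eqref{e:inner} with $X=\psi\cdot(w,0)$, where $\psi=\phi(|x|/16)$. Write $\nabla\psi=-\chi x$, so that $\chi\ge0$. Using $|w|^2|Df|^2=|\partial_wf|^2+|\partial_\theta f|^2+|w|^2|D_yf|^2$, we get
\[
\int2\psi|D_yf|^2+\chi|\partial_xf|^2=\int\chi\big(|\partial_\theta f|^2+|w|^2|D_yf|^2+|\partial_{(0,y)}f|^2\big)+O(\Lambda).
\]
By \eqref{e:outer} and the Cauchy--Schwarz inequality, $\int\chi|\partial_xf|^2\ge a^2\int\chi|f|^2-C\Lambda$. Hence
\[
(a^2-\alpha^2)\int\chi|f|^2\le\int\chi(|\partial_\theta f|^2-\alpha^2|f|^2)+CW.
\]
Cover $\spt(\chi)\setminus\{w=0\}$ by Whitney rings, all similar to a fixed one, whose enlargements lie in $\mathcal S$ and have bounded overlap. Apply the rescaled Lemma \ref{l:ring} to each of them and sum. By \eqref{e:cyl} the last integral is at most $C(W+|a-\alpha|^2)$. Since $a-\alpha$ is small, the quadratic term can be absorbed.\qed

\section{Proof of Theorem \ref{t:all}}

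We prove the following more precise statement.

\begin{proposition}\label{p:unique}
There is a set $\Zf$ of dimension at most $m-3$ for which Theorem \ref{t:all}(i) and the following hold. If $p\in\Ff_{Q,>1}(T)\setminus\Zf$, then $\alpha:=\mathrm I(T,p)\in\mathcal L$. Moreover there are $C,\gamma>0$ and a nontrivial, average-free, $\alpha$-homogeneous Dir-minimizer $u_p$, invariant along a $d$-plane, such that for small $r$
\begin{equation}\label{e:rate}
\|\Gc(r^{1-\alpha}N_{p,r},u_p)\|_{L^2(B_{40})}\le Cr^\gamma.
\end{equation}
\end{proposition}

\begin{proof}
\step{Step 1: Decay of the frequency.} After a countable subdivision, we may assume that there are consecutive $\alpha<\alpha^+$ in $\mathcal L$ with $\mathrm I(T,p)\ge\alpha$ and $\Ib(p,r)\le\alpha^+-c$, for all $p\in S$ and $r\le r_0$. Set
\[
\omega(p,r):=\Ib(p,r)-\alpha+C_1r^\gamma.
\]
If $C_1$ is large, \eqref{e:almost} gives $0<\omega(p,r/2)\le\omega(p,r)-r^\gamma$.

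Fix a dyadic $\tau\le\frac18$. Suppose that $p_0,\dots,p_d\in S$ lie in a ball of small radius $r$ and that $|(p_1-p_0)\wedge\dots\wedge(p_d-p_0)|\ge(\tau r)^d$. This condition does not depend on the order of the points. Proposition \ref{p:gap} and \eqref{e:freqcomp} give
\begin{equation}\label{e:key}
\omega(p_0,4r)\le C_\tau\max_j\big(\omega(p_j,32r)-\omega(p_j,4r)\big).
\end{equation}
Say that $r$ is \emph{slow} for $p$ if $\omega(p,32r)-\omega(p,4r)\le\omega(p,4r)/(2C_\tau)$. If $r$ were slow for all the $p_j$, we would contradict \eqref{e:key} by taking as $p_0$ the point with the largest $\omega(\cdot,4r)$. Therefore, in any ball of radius $r$, the points for which $r$ is slow lie within $\tau r$ of an affine $(d-1)$-plane.

If the indices $k$ for which $\tau^k$ is not slow for $p$ have positive lower density, then $\omega(p,r)$ decays like a power of $r$. Let $S_*$ be the set of points without such a decay. For all $\tau$ and $\eps$, each point of $S_*$ belongs to infinitely many of the sets
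\[
A_K:=\{p\in S:\ \tau^k\text{ is slow for $p$ for all but at most $\eps K$ indices }k\le K\}.
\]
There are at most $2^K$ choices for the exceptional indices. For each choice, we refine a covering one scale at a time. A slow scale multiplies the number of balls by at most $C\tau^{1-d}$, and any other scale by at most $C\tau^{-D}$, where $D$ is the dimension of the ambient Euclidean space and $C=C(D)$. So $A_K$ is covered by $C(\tau)(2C\tau^{1-d-\eps D})^K$ balls of radius $\tau^K$. Given $s>d-1$, we choose $\eps$ and $\tau$ small and sum over $K$ to get $\Hc^s(S_*)=0$.

\step{Step 2: Uniqueness of the blow-up.} Let $p\in S\setminus S_*$. Then $\mathrm I(T,p)=\alpha$ and $|\Ib(p,r)-\alpha|\le Cr^\gamma$, with $C$ and $\gamma$ depending on $p$. By \eqref{e:mono} and \eqref{e:freqcomp},
\[
\int_{B_8\setminus B_{1/2}}|\partial_xf_{p,r}-\alpha f_{p,r}|^2\le Cr^\gamma.
\]
Set $g_r:=r^{1-\alpha}h_{p,r}f_{p,r}$. Integrating along rays and using \eqref{e:compat}, we obtain $\|\Gc(g_{r'},g_r)\|\le Cr^\gamma\|g_r\|$ in $L^2(B_4\setminus B_1)$ for $\frac r2\le r'\le r$. Hence $g_r$ converges there at a power rate to a nonzero limit. By Lemma \ref{l:basic}(iii) and Proposition \ref{p:known}, this limit is the restriction of an $\alpha$-homogeneous Dir-minimizer $u_p$.

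By \eqref{e:compat}, the bounded function $\delta(r):=\|\Gc(g_r,u_p)\|_{L^2(B_4)}$ satisfies $\delta(r)\le2^{-m/2-\alpha}\delta(r/2)+Cr^\gamma$. So it also decays like a power. Finitely many further applications of \eqref{e:compat}, together with \eqref{e:close}, give \eqref{e:rate}.

\step{Step 3: Covering.} Let $V_p:=\{e:\partial_eu_p=0\}$. Since $u_p$ vanishes on $V_p$, we have $\dim V_p\le d$. Subdivide $S\setminus S_*$ into countably many sets $S'$ on each of which $\dim V_p$ is a constant $k$, and \eqref{e:rate} and the bounds
\[
C^{-1}\le\|u_p\|_{L^2(B_1)}\le C,\qquad\int_{B_1}|\partial_eu_p|^2\ge C^{-1}\dist^2(e,V_p)
\]
hold uniformly. Let $p,p'\in S'$ with $r=|p-p'|$ small, and let $e\in V_{p'}$, $|e|\le1$. By \eqref{e:compat} and \eqref{e:rate}, $u_p$ is $Cr^\gamma$-close in $L^2$ to a Dir-minimizer which is $\alpha$-homogeneous about $x'+e$. So $|I_{u_p}(x'+e,\rho)-\alpha|\le Cr^\gamma$ for $\rho\in[4,32]$.

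As $u_p$ is homogeneous about $0$, \eqref{e:mono} gives $\int_{B_1}|\partial_{x'+e}u_p|^2\le Cr^\gamma$. It follows that
\[
\dist(p'-p,V_p)\le C|p'-p|^{1+\gamma},\qquad|V_p-V_{p'}|\le C|p'-p|^\gamma.
\]
By Whitney's extension theorem, $S'$ is locally contained in a $k$-dimensional $C^{1,\gamma}$ submanifold, tangent to $V_p$ at each $p\in S'$. We let $\Zf$ be the union of the sets $S_*$ and of the sets $S'$ with $k<d$.
\end{proof}

\part{Points of density two}\label{part:two}

\section{Adapted charts and main reduction}

From now on $\Sigma$ is smooth and $Q=2$. Replacing $\Sigma$ by $\Sigma\times\R$ if necessary, we assume that $n=2k$. We fix $\alpha\in\frac12\N$, $\alpha\ge\frac32$, and consider only points of $\Ff_{2,>1}(T)\setminus\Zf$ with degree $\alpha$.

\subsection{Adapted metrics}
We use the coordinates
\[
q=(z,y),\qquad z=(w,u)\in\C\times\C^k,\qquad y\in\R^d,\qquad x=(w,y),
\]
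with Euclidean metric $g_0$. The \emph{axis} is $\{z=0\}$. Let $Az:=(w,\alpha u)$. Let $Y$ and $Y'$ be the real vector fields $Az$ and $iAz$, and let $Z:=\sum_a(Az)_a\partial_{z_a}$. The complement of the axis is foliated by the $m$-dimensional \emph{leaves}
\[
\C\times\R^d\ni(t,y)\mapsto(e^{tA}z_0,y).
\]
Away from the axis, both $\{u=0\}$ and the \emph{model}
\[
\Cc:=\{u=\pm\varphi(x)\},\qquad\varphi(x):=w^\alpha e_1,
\]
are unions of leaves.

Given a metric $g$ and a parametrized submanifold $\mathsf X(t,y)$, let $U^h$ be the component of a vector $U$ which is $g$-orthogonal to all the $\mathsf X_{y_i}$. Set $\tilde g(U,W):=g(U^h,W^h)$, extended complex bilinearly, and $J:=|\mathsf X_{y_1}\wedge\dots\wedge\mathsf X_{y_d}|_g$. We consider
\[
L:=2J\,\tilde g(\mathsf X_t,\mathsf X_{\bar t}),\qquad\Phi:=\tilde g(\mathsf X_t,\mathsf X_t).
\]
They are related to the area element $\mathsf a$ by
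\begin{equation}\label{e:LA}
L^2=\mathsf a^2+4J^2|\Phi|^2.
\end{equation}
Let $\Phi_g(q)$ and $\tau_g(q)$ be the values of $\Phi$ and of the Euler--Lagrange expression of $\int L$ on the leaf through $q$. The functional $\int L$ is invariant under reparametrizations of $y$ depending on $t$, so $\tau_g$ has only $z$-components. Moreover $L$ is bilinear in $(\mathsf X_t,\mathsf X_{\bar t})$, and on a leaf $\mathsf X_t=Z$ and $\mathsf X_{t\bar t}=0$. Hence, with smooth coefficients,
\begin{equation}\label{e:structure}
\Phi_g=\sum z_az_b\,F_{ab}(g),\qquad\tau_g=\sum z_a\bar z_b\,G_{ab}(g)\,\partial g.
\end{equation}

\begin{definition}
A smooth metric $g$ is \emph{adapted} if $g(0)$ is a multiple of $g_0$ and $\Phi_g$, $\tau_g$ vanish to infinite order at $0$.
\end{definition}

We suppress the constant multiple. A monomial in $z,\bar z,y$ is \emph{mixed} if it contains some $z_a$ and some $\bar z_b$, and \emph{pure} otherwise. The polynomial vector fields below have only $z$-components.

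\begin{lemma}\label{l:formal}
\begin{itemize}
\item[(a)] If $g(0)=g_0$, there is a smooth $X=\mathrm{id}+O(|q|^2)$ such that $X^*g$ is adapted.
\item[(b)] Let $g$ be adapted. Let $V_0$ be a pure homogeneous polynomial vector field of degree $l\ge2$ with $\sum_a(Az)_aZ\bar V_{0,a}=0$. Then there is $X=\mathrm{id}+V_0+V_1+O(|q|^{l+1})$, with $V_1$ mixed and homogeneous of degree $l$, such that $X^*g$ is adapted. If $V_0$ is tangent to $\{u=0\}$, then $X$ can be chosen to preserve $\{u=0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\tau_g=O(|q|^l)$ and $\Phi_g=O(|q|^{l+1})$, which is always true for $l=2$. Call $\tau_l$ and $\Phi_{l+1}$ the homogeneous terms of these orders. Pull back $g$ by $\mathrm{id}+V$, with $V$ homogeneous of degree $l$. By \eqref{e:structure}, the two terms change by the linearizations at $g_0$, which are
\[
\dot\Phi V=\sum_a(Az)_aZ\bar V_a,\qquad-\dot\tau V=4Z\bar ZV+|Az|^2\Delta_yV-\langle\Delta_yV,Az\rangle_{\C}\,Az.
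\]
The operator $Z$ is diagonal on monomials, and positive on those containing some $z_a$. By \eqref{e:structure}, we can thus choose the pure part of $V$ so as to cancel the part of $\Phi_{l+1}$ which is holomorphic in $z$. The mixed part of $V$ does not affect this part of $\Phi_{l+1}$. Next, $\tau_l$ and $\dot\tau V$ are mixed. On mixed fields of degree $l$ the operator $\dot\tau$ is triangular with respect to the degree in $z,\bar z$, with invertible diagonal. So we can choose the mixed part of $V$ so as to cancel $\tau_l$.

We claim that $\Phi_{l+1}$ then vanishes. Rescale by $r$, apply \eqref{e:LA}, and take the terms of order $r^{l-1}$. If $W$ is a compactly supported variation of a leaf for which the first variation of area vanishes to infinite order in $r$, we find
\begin{equation}\label{e:noether}
\int\tau_l\cdot W=\int\frac4{|Az|^2}\,\mathrm{Re}\big(\bar\Phi_{l+1}\,\dot\Phi W\big).
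\end{equation}
For the tangential variations $W=\xi Az$, with $\xi$ complex valued, we have $\dot\Phi W=|Az|^2Z\bar\xi$. Since $\tau_l=0$, this gives $\bar Z\Phi_{l+1}=0$. So $\Phi_{l+1}$ is holomorphic in $z$, and hence zero.

Induction on $l$ and Borel's lemma prove (a). They also prove (b), if at the first step we take $V_0$ as the pure part. For the last assertion, suppose that all previous corrections are tangent to $\{u=0\}$. This plane is then still minimal to infinite order. On it $\dot\Phi W=0$ for vertical $W$, so \eqref{e:noether} shows that $\tau_l$ is tangent to it. The pure correction can be chosen tangent, by using $V^w$ to cancel all the monomials containing $w$. Since $\dot\tau$ preserves the space of tangent fields, the mixed correction is tangent too.
\end{proof}

\subsection{Harmonic sections}
A \emph{section} is a $\C^k$-valued function on the double cover $\{(x,\pm w^\alpha):w\ne0\}$, which is disconnected if $\alpha\in\N$. We identify the cover with $\Cc$ minus the axis. A section has an even and an odd part with respect to the deck transformation.

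By separation of variables, a harmonic section with locally finite energy in a ball centered on the axis is the orthogonal sum of homogeneous ones, with degrees in $\frac12\N$. Each of these is a finite sum of terms $c(y)|w|^{2i}w^\nu$ and $c(y)|w|^{2i}\bar w^\nu$, where $c$ is a polynomial and $\nu\ge0$. Here $\nu\in\mathbb Z$ for the even part and $\nu\in\alpha+\mathbb Z$ for the odd part. The section is determined by its \emph{pure} terms, those with $i=0$.

Let $\Pc$ be the space of finite sums of homogeneous harmonic sections whose odd part has the form $a(y)w^{\alpha-1}e_1+O(|w|^\alpha)$, with $a$ complex valued. Let $\Pc_K$ consist of those of degree at most $K$, and fix a norm on it. These spaces are graded and invariant under translations along the axis. For $P\in\Pc$, we let $\mathsf n_P(y)\in\C$ be the first component of the coefficient of the odd pure term $\bar w^\alpha$.

\begin{lemma}\label{l:update}
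Let $g$ be adapted, and let $P\in\Pc$ be homogeneous of degree $j>1$ with $\mathsf n_P\equiv0$. Assume that $P$ is even or that $j>\alpha$. Then there is a smooth $X=\mathrm{id}+O(|q|^{\max\{2,\,j-\alpha+1\}})$ such that $X^*g$ is adapted, and $X(\Cc)$ and the graph of $\varphi+P$ are within $O(|x|^{j+1/2})$ of each other.
\end{lemma}

\begin{proof}
We treat the even and the odd part of $P$ successively, using Lemma \ref{l:formal}(b) with $l=j$ and $l=j-\alpha+1$ respectively. To each pure term we associate a field as follows, and $V_0$ is their sum. Here $u\cdot\bar c=\sum u_a\bar c_a$.
\[
\begin{array}{lll}
\text{even:}&c\,w^i&V^u=c\,w^i,\\[2pt]
&c\,\bar w^i,\ i\ge1&V^u=c\,\bar w^i,\quad\bar V^w=-\frac{\alpha i}{\alpha+i-1}(u\cdot\bar c)\,w^{i-1},\\[4pt]
\text{odd:}&a\,w^{\alpha-1}e_1&V^w=-a/\alpha,\\[2pt]
&c\,w^{\alpha+i}&V^u=c\,w^iu_1,\\[2pt]
&c\,\bar w^{\alpha+i},\ i\ge1&V^u=c\,\bar w^i\bar u_1,\quad\bar V^w=-\frac{\alpha(\alpha+i)}{2\alpha+i-1}(u\cdot\bar c)\,w^{i-1}u_1,\\[2pt]
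&c\,\bar w^\alpha,\ c_1=0&V^u=c\,\bar u_1-(\bar u\cdot c)\,e_1.
\end{array}
\]
Each of these fields satisfies $\dot\Phi V=0$, and the last four are tangent to $\{u=0\}$. Let $V=V_0+V_1$. On $\Cc$ we have $|u|\le|x|^\alpha$ with $\alpha\ge\frac32$. Thus, up to $O(|x|^{j+1/2})$, the set $X(\Cc)$ is the graph of $\varphi+P'$, where
\[
P'=V^u(x,0)\qquad\text{or}\qquad P'=D_uV^u(x,0)\,\varphi-\alpha w^{\alpha-1}V^w(x,0)\,e_1
\]
in the even and the odd case respectively. In the odd case we use here that $X$ preserves $\{u=0\}$. The section $P'$ is harmonic, since it is the leading term of the difference of two graphs which are minimal to infinite order. The field $V_1$ contributes to $P'$ only monomials containing positive powers of both $w$ and $\bar w$. So $P'$ has the same pure terms as $P$, and $P'=P$.
\end{proof}

\subsection{Main reduction}
An \emph{adapted chart} at $p$ is a smooth chart of $\Sigma$ centered at $p$ in which the metric is adapted, the oriented tangent plane is $\pi_0:=\{u=0\}$, and \eqref{e:rate} holds with $u_p=\llbracket\varphi\rrbracket+\llbracket-\varphi\rrbracket$. We say that $p$ \emph{satisfies} $(\mathrm A_\beta)$ if, in some adapted chart,
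\begin{equation}\tag{A$_\beta$}
\int_{\Bb_r}\min_\pm|u\mp\varphi(x)|^2\,d\|T\|\le Cr^{m+2(\alpha+\beta)}\qquad\text{for all small }r.
\end{equation}
Theorem \ref{t:smooth} will follow from the next two propositions.

\begin{proposition}\label{p:start}
Every point of $\Ff_{2,>1}(T)\setminus\Zf$ with degree $\alpha$ satisfies $(\mathrm A_\beta)$ for some $\beta>0$.
\end{proposition}

\begin{proposition}\label{p:improve}
For $0<\beta_0<\beta_1$ there is $\delta>0$ with the following property. Let $\beta\in[\beta_0,\beta_1]$, and let $\beta^*$ be the smaller of $\beta+\delta$ and the first element of $\frac12\N$ larger than $\beta$. Then $\Hc^d$-a.e.\ point which satisfies $(\mathrm A_\beta)$ also satisfies $(\mathrm A_{\beta^*})$. The new chart can be chosen to differ from the given one by $O(|q|^{1+\beta})$.
\end{proposition}

\section{First order estimates}

Given an adapted chart, we dilate it by $1/r$ and keep the names $T$ and $g$. Then $g=g_0+O(r)$ in every $C^j$, and the model becomes $\Cc_\kappa:=\{u=\pm\kappa\varphi\}$. We set
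\[
\kappa:=r^{\alpha-1}\le r^{1/2},\qquad\sd(q):=\min_\pm|u\mp\kappa\varphi(x)|.
\]
The symbol $O(r^\infty)$ means $O(r^j)$ for every $j$. By \eqref{e:LA} and \eqref{e:structure}, the leaves have mean curvature $O(r^\infty)/|z|$, and $\pi_0$ has mean curvature $O(r^\infty)$. Moreover, on the axis $\tilde g$ is Hermitian up to $O(r^\infty)$.

Cylinders $\Cb_\rho(x)$ are taken over $\pi_0$, in the region $|u|<1$, where $T$ projects to $2\llbracket\pi_0\rrbracket$. Integrals over sets of the ambient space are with respect to $\|T\|$. By the monotonicity formula, a ball of radius $\rho\geq s$ carries mass at most $Cs^2\rho^d$ in $\{|z|\le s\}$. Finally, let $T_x$ be the slice over $x$. Since $\partial T=0$, for every $1$-Lipschitz $\psi(u)$ we have
\begin{equation}\label{e:BV}
|D\langle T_x,\psi\rangle|(B_\rho)\le C\int_{\Cb_\rho}|\vec T-\vec\pi_0|.
\end{equation}

\begin{lemma}\label{l:height}
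In this setting, let $T$ be minimizing for a metric close to $g_0$ in $C^4$, not necessarily adapted, in which $\pi_0$ has mean curvature at most $\mathsf H\leq 1$. Then, for balls and cylinders centered on $\pi_0$,
\[
\sup_{\spt(T)\cap\Bb_\rho}|u|^2+\rho^{2-m}\int_{\Cb_\rho}|\vec T-\vec\pi_0|^2\le C\rho^{-m}\int_{\Cb_{2\rho}}|u|^2+C\rho^4\mathsf H^2.
\]
\end{lemma}

\begin{proof}
Let $\delta$ be the distance from $\pi_0$. The trace of the Hessian of $\delta^2$ on any $m$-plane is at least $-C(\delta^2+\mathsf H\delta)$. The mean value inequality for $\delta^2+\rho^4\mathsf H^2$ then gives the first bound.

Let $\Omega$ be the pullback of the volume form of $\pi_0$ by the nearest point projection. It is closed, so $T$ minimizes the integral of $\Fc(q,\xi):=|\xi|_g-\langle\Omega,\xi\rangle$. This integrand is comparable to $|\xi-\vec\pi_0|^2$, up to $O(|u|^2+\mathsf H|u|)$. Compare $T$ with its image under $(x,u)\mapsto(x,\zeta(x)u)$, where $\zeta=0$ on $B_{\rho_1}$ and $\zeta=1$ outside $B_{\rho_2}$. The tilt integral over $\Cb_{\rho_1}$ is then at most $C$ times the one over $\Cb_{\rho_2}\setminus\Cb_{\rho_1}$, plus $C(\rho_2-\rho_1)^{-2}\int_{\Cb_{2\rho}}|u|^2+C\rho^{m+2}\mathsf H^2$. Hole filling and the usual iteration give the second bound.
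\end{proof}

For an adapted metric, $\Fc-\Fc_0$ is $O(r)$ with all its derivatives, where $\Fc_0$ is the Euclidean integrand. It also vanishes to second order on $\{u=0,\ \xi=\vec\pi_0\}$, up to $O(r^\infty)$. We will use this to bound the errors in the Euclidean first variation formula.

\subsection{Proof of Proposition \ref{p:start}}
\step{Step 1: The blow-up is conformal.} This is the linear counterpart of a result of Micallef and White \cite{MW}. By \cite[Lemma 3.24 and Proposition 5.1]{DS0}, $u_p$ is a planar Dir-minimizer of the form $\pm\mathrm{Re}(c\,w^\alpha)$. After rotations in the domain and in the target, it is a multiple of $\pm\psi e_1$, where $\psi=w^\alpha+\eta\bar w^\alpha$ and $0\le\eta\le1$.

For small $t>0$, set $s=(w^{2\alpha}+t)^{1/2}$ and $\psi_t=s+\eta\bar s$. For $|w|\ge1$ we have $\psi_t=\psi+v$ with $v=\frac t2(w^{-\alpha}+\eta\bar w^{-\alpha})+O(t^2)$. Take as a competitor $\pm\psi_t$ in the unit disk and $\pm(\psi+\chi v)$ outside it, where $\chi$ is a cutoff. In the disk, the energy per sheet is $\int_{|w|=1}\psi_t\cdot\partial_\nu\psi_t$, which is that of $\psi$ up to $O(t^2)$. Outside it, the energy changes by
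\[
-2\int_{|w|=1}v\cdot\partial_\nu\psi+O(t^2)=-4\pi\alpha\eta t+O(t^2).
\]
Hence $\eta=0$. Since $\alpha\ne1$, a dilation of the coordinates normalizes $u_p$ to $\pm\varphi$. Lemma \ref{l:formal}(a) now provides an adapted chart.

Let $\bar u(x):=\frac12\langle T_x,u\rangle$. By \eqref{e:cm3}, \eqref{e:rate} and Lemma \ref{l:slice}, in every adapted chart
\begin{equation}\label{e:two}
T_x=\llbracket\bar u+\kappa\varphi'\rrbracket+\llbracket\bar u-\kappa\varphi'\rrbracket\qquad\text{with }|\varphi'-\varphi(x)|\le Cr^\gamma,
\end{equation}
for $x\in B_{20}$ outside a set of measure $Cr^\gamma$.

\step{Step 2: Correction of the average.} Suppose that, before rescaling, $|u|\le C|x|^a$ on $\spt(T)$ for some $a\in\,]1,\alpha]$. This holds with $a=1+\gamma$. After rescaling the height is at most $Ch$, where $h=r^{a-1}$. We test the first variation with $\zeta(x)e$, where $e$ is a constant vertical vector. Up to $C\|\zeta\|_{C^1}|\xi-\vec\pi_0|^2$, the Euclidean divergence of this field on a plane $\xi$ is the value on $\xi$ of the form $\sum_i\partial_i\zeta\,d(u\cdot e)\wedge\iota_{\partial_i}dx$. By Stokes' theorem and Lemma \ref{l:height},
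\[
\Big|\int\bar u\,\Delta\zeta\,dx\Big|\le C(rh+h^2)\|\zeta\|_{C^1}.
\]
Also $\|\bar u\|_{BV}\le Ch$ by \eqref{e:BV}. Mollifying, we find that $\bar u$ is within $Cr^ch$ of a harmonic function in $L^1(B_1)$, where $c>0$ is independent of $a\ge1+\gamma$.

This holds at every scale. Comparing the harmonic functions at consecutive dyadic scales, we obtain a single harmonic polynomial $b$ with the same property, after decreasing $c$. It is either zero or homogeneous of some degree $j\ge a$. Using \eqref{e:two}, and the height bound on the exceptional set, we conclude that before rescaling
\[
\int_{\Bb_r}\min_\pm|u-b\mp\varphi|^2\le Cr^{m+2a+c}.
\]
Lemma \ref{l:update} gives a new adapted chart in which this holds with $b=0$. If $a=\alpha$, we are done. Otherwise Lemma \ref{l:height} allows us to replace $a$ by $\min\{\alpha,a+\frac c2\}$, and we repeat the argument finitely many times.\qed

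\subsection{Graphical structure away from the axis}

\begin{lemma}\label{l:graph}
Assume $(\mathrm A_\beta)$ with $\beta\ge\beta_0$, and set $\eps:=r^\beta$. There are $c=c(m,n,\alpha,\beta_0)>0$ and $L=L(m,\alpha)$ such that, for small $r$, the part of $T$ over $B_8\cap\{|w|\ge r^c\}$ is the multiplicity one graph of a section $\kappa(\varphi+\eps v)$, and
\[
\|v\|_{L^2}\le C,\qquad|v|+|Dv|+|D^2v|+|D^3v|\le C|w|^{-L},\qquad|\Delta v|\le Cr^{1/2}|w|^{-L}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{l:height}, $|u|\le C\kappa$ on the support, and $\int_{\Cb_\rho}|\vec T-\vec\pi_0|^2\le C\kappa^2\rho^{m-2}$ for $\rho\ge\ell:=\kappa r^{-1/4}$. On a cylinder of radius $\ell$, the embedding of the chart in Euclidean space is affine up to $Cr\ell^2$, and the excess is at most $Cr^{1/2}$. Apply Theorem \ref{t:flat}(a) to such cylinders and sum. We get
\begin{equation}\label{e:quartic}
\int_{\Cb_\rho}|\vec T-\vec\pi_0|^4\le Cr^c\kappa^2\rho^{m-2}\qquad\text{for }\rho\ge\ell.
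\end{equation}

Fix $x_0\in B_{10}$, let $\phi_\rho:=\phi(|x-x_0|/\rho)$, and set $D(\rho):=\rho^{2-m}\int\phi_\rho|\vec T-\vec\pi_0|^2$. Note that $|\nabla^Tu|^2=|\vec T-\vec\pi_0|^2+O(|\vec T-\vec\pi_0|^4)$. We test the first variation with the horizontal field $\phi_\rho\,(x-x_0)$, dropping the nonnegative radial term, and with the vertical field $\phi_\rho u$. Using \eqref{e:quartic}, we obtain for $\rho\geq\ell$
\[
\rho D'(\rho)\ge-Cr^c\kappa^2,\qquad D(\rho)\le\tfrac12\rho^{2-m}\,T(|u|^2\Delta\phi_\rho\,dx)+Cr^c\kappa^2.
\]
In the second estimate we replace $|u|^2$ by $\kappa^2|w|^{2\alpha}$, using $(\mathrm A_\beta)$. This gives $D(\rho)\le C\kappa^2(\rho^2+\eps\rho^{-m}+r^c)$. Take $\rho=\rho_0$, a small power of $r$. There are at most $C|\log r|$ dyadic scales between $\ell$ and $\rho_0$, so the first estimate yields $D\le Cr^c\kappa^2$ on $[\ell,\rho_0]$.

Now let $\psi(u):=\min_\pm|u\mp\kappa\varphi(x_0)|$. The mean of $\langle T_x,\psi\rangle$ on $B_{\rho_0}(x_0)$ is at most $Cr^c\kappa$. By \eqref{e:BV} it changes by at most $Cr^c\kappa$ from one dyadic scale to the next. Hence $\int_{\Cb_{4\ell}(x_0)}\psi^2\le Cr^c\kappa^2\ell^m$. Theorem \ref{t:flat}(b) then gives $\sd\le Cr^c\kappa$ on the support over $x_0$.

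Thus, where $|w|\ge r^c$, the current splits locally into two pieces near the two sheets of $\Cc_\kappa$. Their projections have constant multiplicities, which equal $1$ by \eqref{e:two}. By Allard's theorem \cite{All} the pieces are smooth graphs. The difference of the minimal surface systems for $T$ and $\Cc_\kappa$ is a linear system for $v$. Its coefficients are within $C(r+\kappa)|w|^{-L}$ of those of the Laplacian, and its right hand side is $O(r^\infty)$. Interior estimates conclude the proof.
\end{proof}

\section{The Caccioppoli inequality}\label{s:cacc}

\subsection{Perturbed charts}
Assume $(\mathrm A_\beta)$ with $\beta\in[\beta_0,\beta_1]$, and fix an integer $K\ge\alpha+\beta_1+2$. We introduce two scales,
\[
\lambda:=r^\gamma,\qquad\mu:=\lambda^{1/(100(K+m))}.
\]
Here $\gamma=\gamma(m,n,\alpha,\beta_0)$ is so small that Lemma \ref{l:graph} applies for $|w|\ge\lambda/4$, and that the finitely many errors of the form $r^c\lambda^{-L}$ appearing below are at most $\lambda$.

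For $P\in\Pc_K$, define a measure on $B_8$ by
\[
\sm_P(B):=\int_{B\cap\{|w|\ge\lambda\}}|v-P|^2\,dx+\frac1{\kappa^2\eps^2}\int_{\{x\in B,\ |w|<\lambda\}}\sd^2\,d\|T\|,
\]
where the first integral is over both sheets. For $x$ on the axis, set
\[
e(x,\rho)^2:=\min_{P\in\Pc_K}\rho^{-m}\sm_P(B_\rho(x)).
\]
If $\rho\ge\mu/4$, the minimizer satisfies $\|P\|\le C\rho^{-K-m/2}\le\lambda^{-1/8}$. From now on we consider only $P$ with $\|P\|\le\lambda^{-1/8}$.

Write $P=b(x)+\mathsf M(x)\varphi-\alpha a(y)w^{\alpha-1}e_1$, where $a,b,\mathsf M$ are polynomials depending linearly on $P$ and $\mathsf M(x)$ is a real linear map. Define
\[
X_P(w,u,y):=\big(w+\eps a(y),\ u+\eps\kappa b(x)+\eps\mathsf M(x)u,\ y\big).
\]
The current $T_P:=(X_P^{-1})_\sharp T$ is minimizing for $g_P:=X_P^*g$, and $\|g_P-g\|_{C^4}\le\eps':=C\eps\lambda^{-1/8}$. Over $\{|w|\ge\lambda/2\}$ it is the graph of $\kappa(\varphi+\eps v_P)$, where $\|v_P-(v-P)\|_{C^2}\le\lambda$ and $|\Delta v_P|\le C\lambda$. Moreover $|\sd\circ X_P-\sd|\le C\kappa\eps'$ where $|u|\le C\kappa$. Consequently, if $B$ and $B'$ are sets at Hausdorff distance at most $\lambda$ from each other, each of the quantities
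\begin{equation}\label{e:comparable}
\sm_P(B)\qquad\text{and}\qquad\frac1{\kappa^2\eps^2}\int_{\{x\in B'\}}\sd^2\,d\|T_P\|
\end{equation}
is at most $C\lambda$ plus $C$ times the other one, evaluated on a $2\lambda$-neighborhood.

Let $\mathscr G$ be the compact manifold of oriented planes $\dot z\wedge i\dot z\wedge\partial_{y_1}\wedge\dots\wedge\partial_{y_d}$, with $\dot z\in\C^{1+k}$ a unit vector. It contains the tangent plane $\xi_q$ of the leaf through $q$. For an oriented plane $\xi$ at $q$, set
\[
\st:=\dist(\xi,\mathscr G),\qquad\mathsf s:=|\xi-\xi_q|,\qquad\sS:=|z|\,\mathsf s.
\]
On the graphical part of $T_P$ we have
\begin{equation}\label{e:ongraph}
\st\simeq\kappa\eps(|\partial_{\bar w}v_P|+|D_yv_P|),\qquad\sS\le C\kappa\eps(|v_P|+|w||Dv_P|).
\end{equation}

\begin{proposition}\label{p:cacc}
Let $B_\rho\subset B_2$ be centered on the axis, with $\rho\ge\mu/4$, and let $\sigma<1$. For small $r$,
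\[
\int_{\Cb_{\sigma\rho}}\st^2\,d\|T_P\|\le C_\sigma\,\kappa^2\eps^2\rho^{-2}\big(\sm_P(B_\rho)+\lambda^{1/4}\big).
\]
\end{proposition}

This inequality needs no information on the topology of $T$ near the axis. Its core is a pointwise estimate. For a metric $g'$, let $\Omega_{g'}$ be the $m$-form dual to the unit tangent $m$-vector of the leaves. Set $\Theta_{g'}:=\iota_{Y^h}\Omega_{g'}$, where $Y^h$ is the component of $Y$ which is $g'$-orthogonal to the $\partial_{y_i}$. Define $G_{g'}$ and $B_{g'}$ by requiring, for all functions $\zeta$ and all $g'$-unit $\xi$,
\begin{equation}\label{e:GB}
\dv^{g'}_\xi(\zeta Y^h)-\langle d(\zeta\Theta_{g'}),\xi\rangle=\zeta\,G_{g'}(q,\xi)+B_{g'}(q,\xi)\cdot d\zeta.
\end{equation}

\begin{lemma}\label{l:pointwise}
Let $\|g'-g\|_{C^4}\le\eps'$, and let $H'$ be the mean curvature of the leaves for $g'$. Up to errors $O(r^\infty)$,
\[
G_{g'}\ge c\,\st^2-C(\sS^2+|H'|\sS+\eps'\mathsf s^2),\qquad|B_{g'}|\le C(\sS^2+\sS\st+\eps'\mathsf s^2).
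\]
\end{lemma}

\subsection{Proof of Lemma \ref{l:pointwise}}
We omit all errors $O(r^\infty)$.

\step{Step 1: Reduction to $g'=g$.} The integrand $|\xi|_{g'}-\langle\Omega_{g'},\xi\rangle$ vanishes to second order at the planes $\xi_q$. The flow of $\zeta Y^h$ preserves each leaf, so the Lie derivative of this integrand also vanishes to second order there. By Cartan's formula, \eqref{e:GB} equals this Lie derivative plus $\zeta\langle d\Omega_{g'},Y^h\wedge\xi\rangle$. Now $Y^h\wedge\xi$ vanishes at $\xi_q$, and its first derivatives there have the form $\nu\wedge\xi_q$ with $|\nu|\le C|z|$. Also $|\langle d\Omega_{g'},\nu\wedge\xi_q\rangle|\le C|H'||\nu|$. Hence, at $\xi=\xi_q$,
\begin{equation}\label{e:critical}
G_{g'}=0,\qquad|\nabla_\xi G_{g'}|\le C|z||H'|,\qquad B_{g'}=0,\qquad\nabla_\xi B_{g'}=0.
\end{equation}
The form $\Theta_{g'}$ is a smooth function of $g'(q)$ and of $z\ne0$, homogeneous of degree one in $z$. So $G_{g'}-G_g$ and $B_{g'}-B_g$ are $O(\eps')$ in $C^2$ as functions of $\xi$. By \eqref{e:critical} and Taylor's formula, it suffices to treat $g'=g$, $\eps'=0$, $H'=0$.

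Since $g$ is adapted, $Y^h$ and $Y'^h$ are orthogonal and have the same length. Therefore
\[
\Theta_g=\tilde g(Y',\cdot)\wedge\mathrm{vol}_y,
\]
where $\mathrm{vol}_y$ is the $d$-form dual to the unit $d$-vector of the planes $\{z=\text{const}\}$. In particular $G=G_g$ and $B=B_g$ are \emph{smooth across the axis}.

\step{Step 2: On the axis.} Let $G_0(y,\xi)$ be the value of $G$ at $z=0$. There $\tilde g$ is Hermitian and close to $g_0$. So $b(U,W):=\tilde g(AU,W)+\tilde g(U,AW)$ is Hermitian and positive in the $z$ variables, and
\[
G_0=\tfrac12\mathrm{tr}_\xi\,b-\langle b(i\,\cdot,\cdot)\wedge\mathrm{vol}_y,\xi\rangle.
\]
By counting dimensions, $\xi$ has an oriented orthonormal basis $f_1,\dots,f_m$ with $f_1,f_2$ orthogonal to the axis and $\jmath:=\mathrm{vol}_y(f_3,\dots,f_m)\in[0,1]$. Then
\[
2G_0=\jmath\,|if_1-f_2|_b^2+(1-\jmath)(|f_1|_b^2+|f_2|_b^2)+\sum_{l\ge3}|f_l|_b^2\ge c\,\st^2,
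\]
and $G_0$ vanishes to second order on $\mathscr G$.

\step{Step 3: First order terms on $\mathscr G$.} We claim that $G$ and $B$ are $O(|z|^2)$ on $\mathscr G$. If $\tilde g$ is Hermitian at $q$, the identity $\tilde g(Y',if)=\tilde g(Y,f)$ shows that $B(q,\cdot)=0$ on $\mathscr G$. Since $\tilde g$ is Hermitian up to $O(|z|)$ and $|Y|\le C|z|$, the claim follows for $B$.

The $g$-norm of $\dot z\wedge i\dot z\wedge\partial_{y_1}\wedge\dots\wedge\partial_{y_d}$ is a Hermitian form in $\dot z$ up to $O(|z|^2)$, because the non-Hermitian part of $\tilde g$ enters quadratically, as in \eqref{e:LA}. The flow of $Y^h$ acts on $z$ by the complex linear maps $e^{tA}$, so it preserves this structure. The value of $d\Theta_g$ on the same $m$-vector is Hermitian in $\dot z$ as well. Thus, up to a positive factor, the term of $G|_{\mathscr G}$ which is linear in $z$ is a Hermitian form in $\dot z$. Write its matrix as $\mathsf h[z]+\mathsf h[z]^*$, with $\mathsf h$ complex linear in $z$. By \eqref{e:critical},
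\[
\mathsf h[z]Az+\mathsf h[z]^*Az=0\qquad\text{for all }z.
\]
The two summands have bidegrees $(2,0)$ and $(1,1)$, so each vanishes. Polarizing the second gives $\mathsf h=0$, which proves the claim.

\step{Step 4: Conclusion.} Let $R$ be either $G-G_0$ or $B$. As a function of $\xi$, it is $O(|z|)$ in $C^2$, its restriction to $\mathscr G$ is $O(|z|^2)$ in $C^2$, and it vanishes to second order at $\xi_q\in\mathscr G$. Let $\xi'\in\mathscr G$ be nearest to $\xi$, so that $|\xi'-\xi_q|\le2\mathsf s$. Then $|R(\xi')|\le C|z|^2\mathsf s^2$, and $|\nabla_\xi R|\le C|z|\mathsf s$ between $\xi'$ and $\xi$. Hence $|R(\xi)|\le C(\sS^2+\sS\st)$. Step 2 and Young's inequality finish the proof.\qed

\subsection{Proof of Proposition \ref{p:cacc}}
All integrals are with respect to $\|T_P\|$. We call \emph{negligible} any term bounded by $C\kappa^2\eps^2\lambda^{1/4}$.

\step{Step 1: The error terms.} We claim that for every $B\subset B_2$
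\begin{equation}\label{e:errors}
\int_{\{x\in B\}}\big(|H'|\sS+\eps'\mathsf s^2\big)\le C\int_{\{x\in B\}}(\sS^2+\sd^2)+\text{negligible},
\end{equation}
where $g'=g_P$. We omit the mean curvature $O(r^\infty)/|z|$ of the leaves for $g$, whose contribution is $O(r^\infty)$.

First consider $H'$ on $\Cc_\kappa$. The set $X_P(\Cc_\kappa)$ is a graph of size $O(\kappa)$ over $\pi_0$, which is minimal up to $O(r^\infty)$. Differentiating the minimal surface operator along the family $X_{tP}(\Cc_\kappa)$ gives $|H'|\le C\kappa\eps'(1+|w|^{\alpha-2})$. For $|w|\ge\lambda$ this improves to $|H'|\le C\kappa\eps\lambda$, because $P$ is harmonic. Off the model we use $|H'|\le C\eps'/|z|$ where $\sd\ge|z|/2$, and $|\nabla H'|\le C\eps'/|z|^2$ elsewhere. Thus
\[
|H'|\le C\eps'\frac{\sd}{|z|^2}+C\kappa\eps\lambda+C\kappa\eps'(1+|z|^{\alpha-2})\mathbf 1_{\{|z|\le C\lambda\}}.
\]
The squares of the last two terms have negligible integral, since $\alpha\ge\frac32$. It remains to estimate $\eps'\int(\mathsf s^2+\sd^2/|z|^2)$.

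Let $\lambda_1:=\eps^{1/(\alpha+1)}$. Where $|z|\ge\lambda_1$ we have $\eps'\le|z|^2$, which gives the first term on the right of \eqref{e:errors}. Where $|z|\le\lambda_1$ we use $\mathsf s\le|\vec T_P-\vec\pi_0|+C|u|/|z|$. By $(\mathrm A_\beta)$,
\[
\int_{\{|w|\le C\lambda_1\}}|u|^2\le C\kappa^2(\eps'^2+\lambda_1^{2\alpha+2})\le C\kappa^2\eps'^2.
\]
Apply Lemma \ref{l:height}, with $\mathsf H=C\kappa\eps'$, on balls of radius comparable to $\lambda_1$ along the axis. On such a ball, the mass bound for tubes gives $\int|u|^2/|z|^2\le C\lambda_1^d|\log r|\sup|u|^2$, up to an arbitrarily high power of $r$. Summing over the balls,
\[
\eps'\int_{\{|z|\le\lambda_1\}}\Big(\mathsf s^2+\frac{\sd^2}{|z|^2}\Big)\le C|\log r|\,\kappa^2\eps'^3\lambda_1^{-2}\le C|\log r|\,\kappa^2\eps^2\lambda^{-3/8}\eps^{\frac{\alpha-1}{\alpha+1}}.
\]
This is negligible because $\alpha>1$, and \eqref{e:errors} follows.

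The integral of \eqref{e:GB} vanishes for compactly supported $\zeta$, since $T_P$ is stationary and has no boundary. Use $\zeta^2$ in place of $\zeta$, with $\zeta$ a cutoff in $x$. For $\sigma\le\sigma_1<\sigma_2<1$, Lemma \ref{l:pointwise} and \eqref{e:errors} give
\begin{equation}\label{e:first}
\int_{\Cb_{\sigma_1\rho}}\st^2\le C\rho^{-2}\Big(\int_{\Cb_{\sigma_2\rho}}(\sS^2+\sd^2)+\text{negligible}\Big).
\end{equation}

\step{Step 2: Estimate of $\sS$.} We claim that for $\sigma_2<\sigma_3<1$
\begin{equation}\label{e:second}
\int_{\Cb_{\sigma_2\rho}}\sS^2\le C\int_{\Cb_{\sigma_3\rho}}(\sd^2+\lambda^2\st^2)+\text{negligible}.
\end{equation}
On $\{|w|\ge\lambda\}$ this follows from \eqref{e:ongraph} and interior estimates for $v_P$. Near the axis we use only that $\partial T_P=0$.

Let $\mathsf c:=u/(\kappa w^\alpha)\in\C^k$, which is defined up to sign, and let $\varpi:=w\,du-\alpha u\,dw=\kappa w^{\alpha+1}d\mathsf c$. From the standard primitive of the K\"ahler form of $\C^k$, subtract the differential of a compactly supported even function, so as to obtain a primitive $\vartheta$ which vanishes at $\pm e_1$. It is invariant under $\mathsf c\mapsto-\mathsf c$. Then $\Xi:=\kappa^2|w|^{2\alpha+2}\mathsf c^*\vartheta$ is a well defined $C^1$ form, polynomial where $|\mathsf c|$ is large. On any plane $\xi$,
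\[
|\Xi|_\xi|\le C|w|\,\sd\,|\varpi|_\xi|,\qquad d\Xi=\tfrac i2\sum_a\varpi_a\wedge\bar\varpi_a+(2\alpha+2)\,d\log|w|\wedge\Xi.
\]
Comparing $\xi$ with the nearest plane of $\mathscr G$, we get
\[
\Big\langle\tfrac i2\sum_a\varpi_a\wedge\bar\varpi_a\wedge dy,\xi\Big\rangle\ge c\,|\varpi|_\xi|^2-C|z|^2\st^2,\qquad\sS\le C(|\varpi|_\xi|+\sd+|z|\st).
\]
For the second inequality, note that $|z|\le C\sd$ if $|u|\ge|w|$. If $|u|\le|w|$, use instead $\dot z-(\dot w/w)Az=(0,\varpi(\dot z)/w)$.

Let $\zeta(x)$ be a cutoff which equals $1$ on $B_{\sigma_2\rho}\cap\{|w|\le\lambda\}$, is supported in $B_{\sigma_3\rho}\cap\{|w|\le2\lambda\}$, and has $|w||\nabla\zeta|\le C$. The identity $T_P(d(\zeta^2\Xi\wedge dy))=0$ and Young's inequality give $\int\zeta^2|\varpi|_\xi|^2\le C\int_{\spt\zeta}(\sd^2+|z|^2\st^2)$. As $|z|\le C\lambda$ there, \eqref{e:second} follows.

\step{Step 3: Iteration.} Combine \eqref{e:first}, \eqref{e:second} and \eqref{e:comparable}. We obtain the desired bound on $\Cb_{\sigma_1\rho}$, with the additional term $C(\lambda/\rho)^2\int_{\Cb_{\sigma_3\rho}}\st^2$. Since $(\lambda/\rho)^2\le\lambda$ is a power of $r$, a fixed number of iterations on nested cylinders makes this term negligible.\qed

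\section{Comparison of the models at nearby points}

Lemma \ref{l:graph} and the next lemma involve only finitely many derivatives of the charts. After a countable subdivision of the set of points satisfying $(\mathrm A_\beta)$, we may thus work under the following assumption. The pieces need not be measurable, and densities will refer to outer measure.

\begin{assumption}\label{a:E}
$E$ is contained in one of the $C^1$ submanifolds $\Gamma$ of Proposition \ref{p:unique}. At each point of $E$ we have fixed an adapted chart in which $(\mathrm A_\beta)$ and \eqref{e:two} hold with uniform constants. The charts and their inverses are uniformly bounded in $C^{N}$, for a large $N=N(m,\alpha,\beta)$. Their differentials at the origin are within $\eps_1$ of each other, for a small $\eps_1=\eps_1(m,n,\alpha,\beta)$.
\end{assumption}

We work in the rescaled chart at a point $0\in E$, and set $\beta':=\min\{\beta,\frac12\}$.

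\begin{lemma}\label{l:compare}
Let $r$ be small and let $p'\in E$ lie, after rescaling, in $\Bb_3$. Let $y'$ be its $y$-coordinate and $x':=(0,y')$.
\begin{itemize}
\item[(a)] For $|y|\le4$, the axis of the chart at $p'$ is within $C\eps$ of the axis.
\item[(b)] $\sd\le C\kappa\eps$ on $\spt(T)\cap\{y=y',\ |w|\le3\}$.
\item[(c)] There is $P'\in\Pc_K$ with $\mathsf n_{P'}(y')=0$ and $\sm_{P'}(B_\rho(x'))\le C\rho^{m+2(\alpha+\beta')}$ for $\frac\mu4\le\rho\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
\step{Step 1: Structure of the second model.} Before rescaling, let $\Psi$ be the transition map from the chart at $p'$. Then $\Psi(\pi_0)$ is a smooth graph $u=b(x)$, and the image of the axis lies over a smooth graph $w=a(y)$. The composition of $\Psi$ with $(w,u,y)\mapsto(w-a(y),u-b(x),y)$ preserves $\pi_0$ and the axis.

Write $w=\varrho^2e^{i\theta}$. On $\Cc$, the $w$-component of this composition is $\varrho^2$ times a smooth nonvanishing function of $(\varrho,\theta,y)$. Its $u$-component is $\varrho^{2\alpha}$ times a smooth function. Hence $\Psi(\Cc)$ is the graph of
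\[
b(x)+f(w-a(y),y),
\]
where $f$ is $\varrho^{2\alpha}$ times a smooth function of $(\varrho,\theta,y)$. At $y'$ the leading term of $f$ is
\begin{equation}\label{e:leading}
c_+\zeta+c_-\bar\zeta,\qquad\zeta=(w+\varsigma\bar w)^\alpha,
\end{equation}
with $(c_+,c_-,\varsigma)\in\C^k\times\C^k\times\C$ within $C\eps_1$ of $(e_1,0,0)$.

\step{Step 2: Size of the difference.} Rescale $x$ by $r$ and $u$ by $r^\alpha$, keeping the names $a,b,f$. Since $p'$ is singular, Lemma \ref{l:graph} gives $|a(y')|\le\lambda$. So $|a|\le C\eps_1$. Set
\[
\Delta_0:=b+f(w-a,y)-\varphi,\qquad\Pi:=b+(f-\varphi)-\alpha a\,w^{\alpha-1}e_1.
\]
On $U:=\{1\le|w|\le2,\ |y|\le4\}$ we have $|\Delta_0|\le C\eps$, by Lemma \ref{l:graph} at the two points. Also
\[
|\Delta_0-\Pi|\le C|a|\big(|a|+\|f-\varphi\|_{C^1}\big)\le C\eps_1|a|\qquad\text{on }U.
\]
For each $\theta$, Taylor's formula shows that $\Pi$ is a polynomial in $(\varrho,y)$ of degree at most $C(\alpha,\beta)$, up to $O(r\eps)$. In its odd part the coefficient of $\varrho^{2\alpha-2}$ has modulus $\alpha|a|$. The equivalence of norms on polynomials gives $\sup|a|\le C\eps+C\eps_1\sup|a|$. For small $\eps_1$, it follows that $a$ and all the coefficients of $\Pi$ are $O(\eps)$. This proves (a), and shows that $\Psi(\Cc)$ and $\Cc_\kappa$ are within $C\kappa\eps$ of each other in the rescaled chart, up to the axis.

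A point of $\spt(T)\cap\{y=y'\}$ satisfies $|w|\ge|x|/2$ in the chart at $p'$. By Lemma \ref{l:graph} at the scale of that point, it is within $C\kappa\eps$ of $\Psi(\Cc)$. This proves (b).

\step{Step 3: The leading terms.} The differential of \eqref{e:leading} with respect to $(c_+,c_-,\varsigma)$ is injective, because the angular frequencies $\alpha$, $-\alpha$ and $\alpha-2$ are distinct. So $(c_+-e_1,c_-,\varsigma)=O(\eps)$. It follows that $\|f-\varphi\|_{C^1}\le C(\eps+r^{1/2})$, and hence $|\Delta_0-\Pi|\le\eps\lambda$ for $|w|\ge\lambda$.

The map $D\Psi(0)$ is conformal. So $\zeta\mapsto c_+\zeta+c_-\bar\zeta$ is conformal for the metric which $g(p')$ induces on $\C^k$, regarded as the quotient by the tangent plane of the graph of $b$. By Step 2, this tangent plane is within $C\kappa\eps$ of $\pi_0$, and $g(p')$ is within $Cr\eps$ of the metric at a point of the axis. The induced metric is therefore within $Cr^{1/2}\eps$ of a Hermitian metric, which is $O(r)$-close to the standard one. The Hermitian product of $c_+$ and $c_-$ is then $O(r^{1/2}\eps)$. Thus the first component of $c_-$ is $O(\eps\lambda)$.

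Both models are minimal up to a high power of $r$, so $\Delta_0/\eps$ has Laplacian $O(\lambda)$ in the interior of $U$. Hence each homogeneous component of $\Pi/\eps$ about $x'$ has Laplacian $O(\lambda)$ as a distribution. Up to $O(\lambda)$, the sum of the components of degree at most $\alpha$ is a polynomial in $x$ plus
\[
\eps^{-1}\big(-\alpha a_1(y)w^{\alpha-1}e_1+(c_+-e_1)w^\alpha+c_-\bar w^\alpha+\alpha\varsigma\,\bar w\,w^{\alpha-1}e_1\big),
\]
where $a_1$ is affine. These functions form a finite dimensional space. So this sum is within $C\lambda$ of some $P'\in\Pc_K$ with $\mathsf n_{P'}(y')=0$. Consequently $|\Delta_0/\eps-P'|\le C\rho^{\alpha+1/2}+C\lambda$ on $B_\rho(x')\cap\{|w|\ge\lambda\}$. Combining this with $(\mathrm A_\beta)$ at $p'$, and with Step 2 on $\{|w|<\lambda\}$, we obtain (c).
\end{proof}

\section{Improvement of the order of contact}

By the Lebesgue density theorem and Egorov's theorem, almost all of $E$ is a countable union of subsets $E_1$ on which the density ratios of $E$ in $\Gamma$ converge to $1$ uniformly. It suffices to prove Proposition \ref{p:improve} at a point $0\in E_1$ which is a density point of $E_1$. Recall that $\Gamma$ is tangent to the axis at $0$. We call $x'=(0,y')\in\overline B_1$ a \emph{good center} if $y'$ is the $y$-coordinate of a rescaled point of $E_1$ near the origin.

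\begin{lemma}\label{l:compact}
Let $r_j\to0$. At scale $r_j$, take a good center $x_j$, a radius $\rho_j\in[\frac\mu4,1]$, a section $P_j\in\Pc_K$ with $\|P_j\|\le\lambda^{-1/8}$, and a number $t_j\ge\mu^K$ with $\sm_{P_j}(B_{\rho_j}(x_j))\le t_j^2\rho_j^m$. Then a subsequence of $t_j^{-1}(v-P_j)(x_j+\rho_j\,\cdot)$ converges, locally uniformly off the axis, to a harmonic section $v_\infty$ with locally finite energy in $B_1$. The correspondingly rescaled measures $\sm_{P_j}$ converge to $|v_\infty|^2dx$ in $B_1$.
\end{lemma}

\begin{proof}
We drop the index $j$. Convergence off the axis follows from Lemma \ref{l:graph}. Fix a product $\{|w|<\rho'\}\times B'$, where $B'$ is a ball of the axis, which after rescaling is a fixed set compactly contained in $B_1$. All integrals below are over this product. Set $\mathsf U:=\kappa^2\eps^2t^2\rho^m$. By Proposition \ref{p:cacc} and \eqref{e:comparable},
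\begin{equation}\label{e:U}
\int(\sd^2+\rho^2\st^2)\,d\|T_P\|\le C\mathsf U.
\end{equation}
In particular $\partial_{\bar w}v_\infty$ and $D_yv_\infty$ are locally square integrable, by \eqref{e:ongraph}.

Let $\mathcal Y\subset B'$ be the Borel set of those $y$ for which Lemma \ref{l:compare}(b) holds. By the choice of $E_1$, $|B'\setminus\mathcal Y|=o(\rho^d)$.

\step{Slices in $\mathcal Y$.} If $f$ is a section with compact support in a punctured disk, then
\[
\int|f|^2|w|^{-3/2}\le C\int|\partial_{\bar w}f|^2|w|^{1/2}.
\]
Indeed, for each Fourier mode $\nu\in\frac12\mathbb Z$ this is a one-dimensional Hardy inequality with constant $4(\nu+\frac14)^{-2}$. For $y\in\mathcal Y$ we have $|v_P(\cdot,y)|\le C\lambda^{-1/8}$. So cutting off $v_P$ at $|w|\sim\lambda$ costs at most $C\lambda^{1/4}$. Cutting it off also at $|w|\sim\rho'$, integrating in $y$, and using \eqref{e:U}, we get
\begin{equation}\label{e:hardy}
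\int_{\mathcal Y}\int_{\lambda\le|w|\le\rho'/2}|v_P|^2\,(|w|/\rho)^{-3/2}\le Ct^2\rho^m.
\end{equation}

\step{The remaining slices.} Let $\omega_0$ be the K\"ahler form of $\C^{1+k}$. For small fixed $\sigma>0$, let $\chi=\phi(|w|/(\sigma\rho))$, and let $F(y)$ be the integral of $\chi\sd^2\omega_0$ over the slice of $T_P$ at $y$. Then $\int|F|\le C\mathsf U$. Since $\partial T_P=0$, the derivatives of $F$ are given by the forms $d(\chi\sd^2)\wedge\omega_0\wedge\iota_{\partial_{y_i}}dy$. These contain three $z$-differentials, so they vanish on $\mathscr G$. As $\sd\le C\kappa\le\sigma\rho$,
\[
|DF|(B')\le C\int\sd\,\st\,d\|T_P\|\le C\mathsf U/\rho.
\]
By the Sobolev inequality for $BV$ functions, $\int_{B'\setminus\mathcal Y}|F|=o(\mathsf U)$. By \eqref{e:hardy} and the definition of $\mathcal Y$, $\int_{\mathcal Y}|F|\le(C\sigma^{3/2}+o(1))\mathsf U$. Finally $1-\langle\omega_0\wedge dy,\xi\rangle\le C\st^2$, so
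\[
\int\chi\sd^2\,d\|T_P\|\le\int F+C\kappa^2\int\st^2\,d\|T_P\|\le(C\sigma^{3/2}+o(1))\,\mathsf U.
\]
By \eqref{e:comparable}, the rescaled measures do not concentrate on the axis.

It remains to see that $v_\infty$ has finite energy. By \eqref{e:hardy}, $|v_\infty|^2|w|^{-3/2}$ is locally integrable. On almost every slice, in a conformal coordinate of the cover, $v_\infty$ is the sum of the Cauchy transform of its $\bar\partial$-derivative and of a function holomorphic on the punctured disk. The former belongs to $W^{1,2}$. The weighted bound excludes all negative powers in the latter. Hence the energy on a smaller disk is at most $C\int(|\partial_{\bar w}v_\infty|^2+|v_\infty|^2)$, and we integrate in $y$.
\end{proof}

Let $e_\infty(x,\sigma)$ be defined like $e$, with $|v_\infty-P|^2dx$ in place of $\sm_P$. By Lemma \ref{l:compact}, the rescaled functions $e/t_j$ converge to $e_\infty$ on balls compactly contained in $B_1$, and $e_\infty(0,1)\le1$. Since $\Pc_K$ is graded,
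\begin{equation}\label{e:series}
e_\infty(0,\sigma)^2=\sum_{j\in\frac12\N}a_j^2\,\sigma^{2j},
\end{equation}
where $a_j$ is the distance from $\Pc_K$ of the component of $v_\infty$ of degree $j$.

\subsection{Proof of Proposition \ref{p:improve}}
All radii in Steps 1 and 2 are dyadic, and $r$ is small. Set $s:=\alpha+\beta'/2$, so that $s\notin\frac12\N$.

\step{Step 1: Decay at every good center.} We use a three annulus argument, as in \cite{Sim85}. Let $x'$ be a good center, let $\rho\in[\mu,1]$, and suppose that $e(x',\rho/2)\ge\mu^K$. We claim that
\begin{equation}\label{e:three}
e(x',\rho/2)\ge2^{-s}e(x',\rho)\quad\Longrightarrow\quad e(x',\rho/4)\ge2^{-s}e(x',\rho/2).
\end{equation}
Otherwise we apply Lemma \ref{l:compact}, with $P$ optimal at radius $\rho$ and $t=2^se(x',\rho/2)$. In the limit, $\sigma^{-2s}e_\infty(0,\sigma)^2$ equals $1$ at $\sigma=\frac12$ and is at most $1$ at $\sigma=\frac14$ and $\sigma=1$. By \eqref{e:series} it is strictly convex in $\log\sigma$, a contradiction.

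Next we claim that $e(x',\rho/2)\le2^{-s}e(x',\rho)+\mu^{\beta'/4}\rho^s$. If this failed, we could iterate \eqref{e:three} down to a radius comparable to $\mu$, where we would find $e\ge c\mu^{\alpha+3\beta'/4}$. But Lemma \ref{l:compare}(c) gives $e\le C\mu^{\alpha+\beta'}$ there. Iterating the claim, we conclude that
\begin{equation}\label{e:decay1}
e(x',\rho')\le(\rho'/\rho)^se(x',\rho)+C\mu^{\beta'/5}\rho'^{\,s}\qquad\text{for }\mu\le\rho'\le\rho\le1.
\end{equation}

\step{Step 2: Fast decay at the origin.} We claim that
\begin{equation}\label{e:decay2}
e(0,\rho/2)\le2^{-K}\max\{e(0,\rho),\rho^K\}\qquad\text{for }\mu^{\beta'/(10K)}\le\rho\le1.
\end{equation}
If not, we apply Lemma \ref{l:compact} with $t=\max\{e(0,\rho),\rho^K\}\ge\mu^{\beta'/10}$. Since $0$ is a density point of $E_1$, every point $x$ of the axis in $B_1$ is a limit of rescaled good centers. So \eqref{e:decay1} gives $e_\infty(x,\sigma)=O(\sigma^s)$ at each such point.

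Thus, at every point of the axis, the components of $v_\infty$ of degree at most $\alpha$ belong to $\Pc$. This means that the odd pure terms of $v_\infty$ with $\nu<\alpha-1$ vanish identically, and that those with $\nu=\alpha-1$ are complex multiples of $w^{\alpha-1}e_1$. Hence all the homogeneous components of $v_\infty$ at $0$ belong to $\Pc$. In \eqref{e:series} we then have $a_j=0$ for $j\le K$. So $e_\infty(0,\frac12)\le2^{-K-1/2}$, a contradiction.

\step{Step 3: A single correction.} By \eqref{e:decay2}, $e(0,\rho)\le C\rho^K$ for $\rho=\mu^{\beta'/(10K)}=:r^{\delta_0}$. Here $\delta_0\in\,]0,\frac14[$ is independent of $\beta\in[\beta_0,\beta_1]$. Return to the original scale and let $\varrho=r^{1+\delta_0}$. Since $K\ge\alpha+\beta+2$, for every small $\varrho$ there is $P_\varrho\in\Pc_K$ with
\begin{equation}\label{e:gain}
\int_{\Cb_\varrho}\dist^2\big(\cdot,\mathrm{graph}(\varphi+P_\varrho)\big)\,d\|T\|\le C\varrho^{m+2(\alpha+\beta+\delta_0)}.
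\end{equation}
The same bound holds sheet by sheet on the graphical region. Comparing two consecutive scales there, we get $\sup_{B_\varrho}|P_\varrho-P_{\varrho/2}|\le C\varrho^{\alpha+\beta+\delta_0}$.

Let $\delta:=\delta_0/2$, and choose $\delta'\in[\delta,\delta_0]$ with $\beta+\delta'\notin\frac12\N$. Summing over dyadic scales, the components of $P_\varrho$ of degree less than $\alpha+\beta+\delta'$ converge to some $P\in\Pc_K$, and the others contribute $O(\varrho^{\alpha+\beta+\delta'})$ on $B_\varrho$. So \eqref{e:gain} holds with $P$ and $\delta'$ in place of $P_\varrho$ and $\delta_0$. By $(\mathrm A_\beta)$, $P$ has no component of degree less than $\alpha+\beta$. If $\beta\notin\frac12\N$, this already gives $(\mathrm A_{\beta^*})$ in the same chart.

\step{Step 4: The correction is conformal.} Let $\beta\in\frac12\N$. Then $P$ is homogeneous of degree $\alpha+\beta$, and $\sm_P(B_2)\to0$ as $r\to0$. Fix a point $(0,y_0)\in B_{1/2}$ and good centers $x'=(0,y')$ converging to it. Let $P^\rho$ be the minimizer in the definition of $e(x',\rho)$.

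By \eqref{e:decay1}, $e(x',\rho)\le C\rho^s$ for $\rho\ge\mu$. Hence $|\mathsf n_{P^\rho}(y')-\mathsf n_{P^{2\rho}}(y')|\le C\rho^{\beta'/2}$. For $\rho$ comparable to $\mu$, Lemma \ref{l:compare}(c) gives $|\mathsf n_{P^\rho}(y')|\le C\mu^{\beta'}$. Summing, we obtain $|\mathsf n_{P^\rho}(y')|\le C\rho^{\beta'/2}$ for all dyadic $\rho\ge\mu$. For fixed $\rho$ we have $P^\rho\to P$ as $r\to0$. Letting then $\rho\to0$, we find $\mathsf n_P(y_0)=0$.

So $\mathsf n_P\equiv0$. Lemma \ref{l:update} gives an adapted chart in which $(\mathrm A_{\beta+\delta})$ holds, and which differs from the given one by $O(|q|^{1+\beta})$.\qed

\section{Proof of Theorem \ref{t:smooth}}

There are countably many values of $\alpha$, and $\Hc^d(\Zf)=0$. By Proposition \ref{p:start}, each remaining point satisfies $(\mathrm A_{1/i})$ for some $i\in\N$. For each $i$ we iterate Proposition \ref{p:improve}. The exponents tend to infinity, and at each step we lose a null set. So $\Hc^d$-a.e.\ point of $\Ff_{2,>1}(T)$ satisfies $(\mathrm A_\beta)$ for every $\beta$.

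At such a point the Taylor polynomials of the successive charts stabilize. By Borel's lemma there is a single smooth chart in which $(\mathrm A_\beta)$ holds for all $\beta$. The monotonicity formula turns this into the pointwise bound in (ii). If we have replaced $\Sigma$ by $\Sigma\times\R$, we project back to $\Sigma$. The projection is an embedding near $p$ on the $(m+2)$-dimensional submanifold $\{u_2=\dots=u_k=0\}$ containing the model, and it does not increase distances. This proves (ii).

To prove (i), fix $l\in\N$ and let $E$ be as in Assumption \ref{a:E}, with $\beta=l$. Write the axes of the charts as graphs over a fixed $d$-plane. By Lemma \ref{l:compare}(a), the graphs at nearby points $p,p'\in E$ differ by at most $C|p-p'|^{l+1}$ on a ball of radius comparable to $|p-p'|$. Their Taylor polynomials of degree $l$ therefore satisfy the hypotheses of Whitney's extension theorem. So $E$ is locally contained in a $C^l$ submanifold.

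Finally, write one of the submanifolds $\Gamma$ locally as the graph of a $C^1$ map $\psi$. For each $l$, the projection of $\Gamma\cap\Ff_{2,>1}(T)$ is covered, up to a null set, by countably many closed sets on which $\psi$ agrees with a $C^l$ map. Discarding a set of arbitrarily small measure, we find a compact set $F$ and maps $\psi_l\in C^l$, $l\in\N$, all equal to $\psi$ on $F$. For $i\le l\le l'$ we have $D^i\psi_l=D^i\psi_{l'}$ almost everywhere on $F$, and everywhere after shrinking $F$ slightly. These derivatives form a Whitney jet of infinite order. Hence $\psi|_F$ has a $C^\infty$ extension, and (i) follows.\qed

\begin{thebibliography}{99}
\bibitem{All} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.
\bibitem{Alm} F.~J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.
\bibitem{BDF} C. Brena, C. De Lellis and F. Franceschini, \emph{$C^\infty$ rectifiability of stationary integral varifolds}, preprint, 2025.
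\bibitem{CS} G. Caldini and A. Skorobogatova, \emph{Hausdorff measure bounds for density-$Q$ flat singularities of minimizing integral currents}, arXiv:2504.19234.
\bibitem{CN} J. Cheeger and A. Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. \textbf{66} (2013), 965--990.
\bibitem{DMSV} C. De Lellis, A. Marchese, E. Spadaro and D. Valtorta, \emph{Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps}, Comment. Math. Helv. \textbf{93} (2018), 737--779.
\bibitem{DMS} C. De Lellis, P. Minter and A. Skorobogatova, \emph{The fine structure of the singular set of area-minimizing integral currents III: frequency $1$ flat singular points and $\Hc^{m-2}$-a.e.\ uniqueness of tangent cones}, arXiv:2304.11553.
\bibitem{DSk1} C. De Lellis and A. Skorobogatova, \emph{The fine structure of the singular set of area-minimizing integral currents I: the singularity degree of flat singular points}, arXiv:2304.11552.
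\bibitem{DSk2} C. De Lellis and A. Skorobogatova, \emph{The fine structure of the singular set of area-minimizing integral currents II: rectifiability of flat singular points with singularity degree larger than $1$}, arXiv:2304.11555.
\bibitem{DS0} C. De Lellis and E. Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. \textbf{211} (2011), no.~991.
\bibitem{DS1} C. De Lellis and E. Spadaro, \emph{Multiple valued functions and integral currents}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{14} (2015), 1239--1269.
\bibitem{DS2} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents I: gradient $L^p$ estimates}, Geom. Funct. Anal. \textbf{24} (2014), 1831--1884.
\bibitem{DS3} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents II: center manifold}, Ann. of Math. \textbf{183} (2016), 499--575.
\bibitem{DS4} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents III: blow-up}, Ann. of Math. \textbf{183} (2016), 577--617.
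\bibitem{Giu} E. Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.
\bibitem{HR} \emph{Higher regularity and analyticity of $C^{1,\alpha}$ singular strata}, preprint, arXiv:2612.20558.
\bibitem{Kr} B. Krummel, \emph{Constant frequency and the higher regularity of branch sets}, preprint, 2014.
\bibitem{KW0} B. Krummel and N. Wickramasekera, \emph{Fine properties of branch point singularities: Dirichlet energy minimizing multi-valued functions}, arXiv:1711.06222.
\bibitem{KW3} B. Krummel and N. Wickramasekera, \emph{Analysis of singularities of area-minimizing currents, Part III: branch points of planar frequency $\neq2$, higher order asymptotics, and the local topology}, arXiv:2607.13356.
\bibitem{KW4} B. Krummel and N. Wickramasekera, \emph{Analysis of singularities of area-minimizing currents, Part IV: branch points of planar frequency $\geq2$, asymptotic normal forms, local topology and singular-set structure}, arXiv:2611.40208.
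\bibitem{Liu} Z. Liu, \emph{On a conjecture of Almgren: area-minimizing surfaces with fractal singularities}, arXiv:2110.13137.
\bibitem{Men} U. Menne, \emph{Second order rectifiability of integral varifolds of locally bounded first variation}, J. Geom. Anal. \textbf{23} (2013), 709--763.
\bibitem{MW} M. Micallef and B. White, \emph{The structure of branch points in minimal surfaces and in pseudoholomorphic curves}, Ann. of Math. \textbf{141} (1995), 35--85.
\bibitem{NV} A. Naber and D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. \textbf{185} (2017), 131--227.
\bibitem{Sim85} L. Simon, \emph{Isolated singularities of extrema of geometric variational problems}, Lecture Notes in Math. \textbf{1161}, Springer, 1985, 206--277.
\bibitem{Sim93} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. \textbf{38} (1993), 585--652.
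\end{thebibliography}

\end{document}
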